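# The Lusztig–Vogan bijection for classical groups, and Dynkin weights in all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Lusztig–Vogan bijection for all symplectic, orthogonal and spin groups. The answer is a short combinatorial algorithm, explicit in both directions, and it covers every nilpotent orbit and every irreducible representation of its centralizer. We also prove, uniformly in all types, that the Dynkin weight of any nilpotent orbit of the Langlands dual group corresponds to a local system on the dual orbit.

## 1. Introduction

Let $G$ be a connected complex reductive group with maximal torus $T$, dominant weights $\Lambda^+$ and nilpotent cone $\mathcal N\subset\mathfrak g$. Let $\Omega$ be the set of pairs $x=(O,\sigma)$, where $O=G\cdot e$ is a nilpotent orbit and $\sigma$ is an irreducible representation of $G^e$. Equivalently, $\sigma$ is an irreducible representation of the centralizer $Q$ of an $\mathfrak{sl}_2$-triple $(e,h,e^-)$. We call $\sigma$ a *local system* if it is trivial on $Q^\circ$.

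The set $\Omega$ indexes the simple equivariant perverse coherent sheaves $IC(x)$ on $\mathcal N$ [AB]. For $\lambda\in\Lambda^+$, let $A_\lambda$ be the direct image of the line bundle $\mathcal O(\lambda)$ on the Springer resolution. Its space of sections is $I_\lambda=\operatorname{Ind}_T^G\lambda$.

**Theorem** (Bezrukavnikov [B1]; see also [A2]). *The $A_\lambda$ are perverse. There is a unique bijection $\Phi:\Omega\to\Lambda^+$ such that $IC(x)$ occurs exactly once as a composition factor of $A_{\Phi(x)}$, and every other factor $IC(y)$ has $\Phi(y)<\Phi(x)$.*

This bijection was conjectured by Lusztig [L] and Vogan [V3]. As a virtual representation of $G$,
$$IC(x)=\pm I_{\Phi(x)}+\sum_{\mu<\Phi(x)}c_\mu I_\mu. \tag{1}$$

### Previous results

The theorem does not say what $\Phi$ is. Individual values can be found by recursive algorithms that pass through all smaller weights [O, AV]. To my knowledge, explicit descriptions were available in the following cases.

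- **The whole bijection:** type $A$, by Achar [A1] with a simplification by Rush [R], and $G_2$, by Zhang (see [W2, §1]).
- **Minimal orbits:** by Liang and Zhang (see [W2, §1]).
- **The trivial local system:** by Chmutova and Ostrik [CO], for orbits resolved by some $T^*(G/P)$ and in tables of small rank.
- **Other local systems:** by Wong, on classical orbits [W1] and, for representations of Lusztig's quotient, on exceptional Richardson orbits [W2].

Chmutova and Ostrik asked whether every Dynkin weight of the dual group corresponds to a local system. Achar and Sommers [AS] conjectured that it does, on the dual orbit. Wong proved this in classical types [W1] and when the dual orbit is an exceptional Richardson orbit [W2].

### New results

**Theorem A**, stated in §2, computes $\Phi$ and $\Phi^{-1}$ completely for $Sp_{2n}$, $SO_N$ and $Spin_N$. Together with [A1], it determines the bijection in every classical type.

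By [B2], it therefore identifies the two-sided cell containing the shortest element of each double coset $Wt_\lambda W$ in a classical affine Weyl group. It also gives the canonical distinguished involutions of [CO] in all ranks.

**Theorem B.** *Let $G$ be semisimple and adjoint, of any type. Let $O^\vee$ be any nilpotent orbit in the dual Lie algebra, $h^\vee\in\Lambda^+$ its Dynkin weight, and $O$ its Barbasch–Vogan dual. Then $\Phi^{-1}(h^\vee)=(O,\sigma)$ for a local system $\sigma$.*

*More precisely, let $\widetilde O\to O$ be the cover attached to $O^\vee$ in [LMM], chosen maximal in its equivalence class. Then $\sigma$ occurs in its permutation local system, and*
$$\mathbb C[\widetilde O]=cI_{h^\vee}+\sum_{\mu<h^\vee}c_\mu I_\mu,\qquad c\ne0.$$

This answers the question of [CO]. It proves, for all orbits, the Achar–Sommers conjecture as stated in [W2, Conjecture 2.9]. The formulation in [AS] defines its cover using Lusztig's quotient, and I do not compare that cover with $\widetilde O$. I also do not compute the whole bijection in exceptional types.

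### Method

We replace $IC(x)$ by the character of its free resolution on $\mathfrak g$, and remove the longest rows of the Jordan type by specializing this character. This bounds $\Phi^{-1}(\lambda)$ from below, and a counting argument shows that the bound is exact.

The successive specializations are modelled on the Gordon filtration of Feigin and Stoyanovsky [FS]. The pair step below is a version of the particle decomposition used by Warnaar for the Andrews–Gordon identities [Wa]. Lemma 3 is a $K$-theoretic analogue of Kraft–Procesi row removal [KP].

## 2. The algorithm

Let $V$ be an $N$-dimensional space with a nondegenerate form, and put $n=\lfloor N/2\rfloor$. Set $\varepsilon=0$ if the form is symplectic and $\varepsilon=1$ if it is symmetric. There are three cases.

- **(C)** $V$ is symplectic and weights lie in $\mathbb Z^n$.
- **(O)** $V$ is orthogonal and weights lie in $\mathbb Z^n$.
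- **(S)** $V$ is orthogonal and weights lie in $(\frac12+\mathbb Z)^n$.

A *state* is a dimension $N$ together with a weight $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$. Dominant weights with $\lambda_n<0$ reduce to states by an outer automorphism.

Let $m_c$ be the multiplicity of $c$ in the list $\pm\lambda_1,\dots,\pm\lambda_n$, with one extra $0$ if $N$ is odd. The *sites* are $1,2,3,\dots$ in cases (C) and (O), and $\frac12,\frac32,\dots$ in case (S). Put
$$k=\max_{a\text{ a site}}(m_a+m_{a+1}),\qquad
b=\begin{cases}2\lceil (m_0+m_1)/2\rceil-\varepsilon&\text{in (C), (O)},\\ 2(m_0+m_{1/2})-1&\text{in (S)}.\end{cases}$$
Put $\kappa=2\lceil k/2\rceil$ if $\varepsilon=0$, and $\kappa=2\lfloor k/2\rfloor$ if $\varepsilon=1$.

While $N>0$, pass to a smaller state $(N',\lambda')$ by one of two steps.

**Pair step, if $k\ge b$.** Let $a$ be the largest site with $m_a+m_{a+1}=k$. Output two rows of length $k$, with the label
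$$d=a\,m_a+(a+1)m_{a+1}-\sum_{|c|<a}m_c-\kappa .$$
Delete the entries $a$ and $a+1$ from $\lambda$, subtract $2$ from all larger entries, and set $N'=N-2k$.

**Single step, if $k<b$.** Output one row of length $b$ and set $N'=N-b$. Delete the entries $\le1$, subtract $1$ from the others, and append zeros until there are $\lfloor N'/2\rfloor$ entries.

Let $p(\lambda)$ be the partition formed by the rows. Lemma 1 shows that they appear in weakly decreasing order. The rows of a given length $i$ come from pair steps with labels $d^{(i)}=(d_1\ge\dots\ge d_t\ge0)$, followed by at most two single steps.

Let $e$ have Jordan type $p(\lambda)$. Its reductive centralizer in the full isometry group is $\prod_iG(M_i)$. Here $\dim M_i$ is the number of rows of length $i$. The group $G(M_i)$ is orthogonal if $i\equiv\varepsilon\pmod 2$, and symplectic otherwise.

Each pair step gives a subgroup $\mathbb C^*$, acting by $z^{\pm1}$ on two mutually dual isotropic Jordan blocks. Together with one $SO_2$ for each two equal single rows, these form a maximal torus of the centralizer. Let $d(\lambda)$ be the weight given by the labels, and by $0$ on the extra factors.

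If there is no single step, we fix these choices as follows. We take $e$ regular in the standard Levi subgroup $\prod GL_k\subset GL_n$, with one factor for each step. The torus is the centre of this Levi subgroup.

In cases (C) and (O) we also need signs. Let $\ell(\lambda)$ be the number of nonzero entries of $\lambda$, and $r(\lambda)$ the number of rows of $p(\lambda)$. Put
$$\theta(\lambda)=\ell(\lambda)+\varepsilon\left\lfloor\frac{r(\lambda)-1}2\right\rfloor \pmod 2.$$
If $\nu\to\nu'$ is the last step producing rows of length $i$, set
$$\delta_i=\begin{cases}\theta(\nu)&\text{if it is a single step},\\ \theta(\nu')&\text{if it is a pair step}.\end{cases}$$
For a partition $\mu$, write $[\mu]$ for Weyl's irreducible representation of $G(M)$ on traceless tensors of shape $\mu$. Define
$$\sigma(\lambda)=\boxtimes_i\ \sigma_i,\qquad \sigma_i=[d^{(i)}]\otimes{\det}^{\delta_i}.$$

**Theorem A.** *For every state $\lambda$ we have $\Phi^{-1}(\lambda)=(G\cdot e,\sigma)$, where $e$ is as above and $\sigma$ has extremal weight $d(\lambda)$. Moreover:*

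1. *For $G=Sp(V)$, we have $\sigma=\sigma(\lambda)$.*
2. *For $G=SO(V)$, $\sigma$ is the constituent of the restriction of $\sigma(\lambda)$ that contains the weight $d(\lambda)$. The restriction is irreducible if $m_0>0$.*
3. *For $G=Spin(V)$ and half-integral $\lambda$, $\sigma$ is the unique irreducible representation with extremal weight $d(\lambda)$ on which the centre of $G$ acts by $\lambda$.*

**Example.** For $Sp_{16}$ the algorithm gives
$$(7,4,3,3,1,0,0,0)\xrightarrow{\ 8\ }(6,3,2,2)\xrightarrow{\ 3,3;\ d=3\ }(4)\xrightarrow{\ 1,1;\ d=2\ }\varnothing .$$
So this weight corresponds to the orbit $(8,3,3,1,1)$ and the representation $\det\boxtimes[3]\boxtimes[2]$ of $O_1\times Sp_2\times Sp_2$.

The weight $(3,2,2,1,0)$ gives the trivial local system on $(4,3,3)$ for $Sp_{10}$, and on $(3,3,3,1,1)$ for $SO_{11}$. Both values agree with the tables of [CO].

## 3. Reversing the algorithm

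Primes refer to the state after one step. In cases (C) and (O), let $\pi\in\{0,1\}$ be the parity of $m_0+m_1$.

**Lemma 1.**

(a) *In a pair step, $k',b'\le k$ and $d\ge0$. If the next step is a pair step of the same length, then $d'\le d$. The state $\lambda$ is determined by $(\lambda',k,d)$.*

(b) *In a single step, $k'<b$ and $b'\le b$. In case (S), $b'<b$ and $\lambda$ is determined by $(\lambda',b)$. In cases (C) and (O), $\lambda$ is determined by $(\lambda',b,\pi)$, we have $\theta(\lambda)=\theta(\lambda')+\pi$, and $b'=b$ forces $\pi=0$ and $\pi'=1$.*

(c) *The state $\lambda$ is determined by $p(\lambda)$ together with $\sigma(\lambda)$ in case (C), with $\sigma(\lambda)$ up to tensoring by $\det_V$ in case (O), and with $d(\lambda)$ in case (S).*

*Proof.* (a) We have $m'_c=m_c$ for $0\le c<a$, and $m'_c=m_{c+2}$ for $c\ge a$. The choice of $a$ gives $m_{a+2}<m_a$. Hence $m'_c+m'_{c+1}\le k$ at every site, with strict inequality if $c\ge a-1$. If $a_0$ is the smallest site, then $m'_{a_0}\le m_{a_0}$, so $b'\le b\le k$.

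For a site $c$ put
$$t_c=(c+1)k-m'_c-\sum_{|i|<c}m'_i-\kappa .$$
This depends only on $(\lambda',k)$, and $t_{c+1}-t_c=k-m'_c-m'_{c+1}\ge0$. Also $d=t_a-(m_a-m'_a)<t_a$. If $a>a_0$, then $d-t_{a-1}=k-m_{a-1}-m_a\ge0$. Therefore
$$a=\min\{c:t_c>d\},\qquad m_a=m'_a+t_a-d,\qquad m_{a+1}=k-m_a, \tag{2}$$
which recovers $\lambda$. If the next step is a pair step of length $k$, then $a'\le a-2$ and $d'=t_{a'}\le d$.

The same inequalities give
$$d\ge(a_0+1)k-m_{a_0}-m_0-\kappa. \tag{3}$$
In cases (C), (O) and (S) the right side is, respectively,
$$2\lfloor k/2\rfloor-m_0-m_1,\qquad 2\lceil k/2\rceil-m_0-m_1,\qquad \tfrac{k-b-1}2+(k\bmod 2).$$
Each is nonnegative because $b\le k$ and $b\equiv\varepsilon\pmod2$.

(b) Here $m'_c=m_{c+1}$ at every site, so $k'\le k<b$.

In case (S), $m'_0=1-m_0$, so $(\lambda',b)$ determines $\lambda$. Moreover $b+b'=2(m_{1/2}+m_{3/2})<2b$.

In the other cases,
$$m_1=m'_0+\pi-\varepsilon,\qquad m_0=b+\varepsilon-\pi-m_1, \tag{4}$$
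which recovers $\lambda$. It also gives
$$b'=m_1+m_2-\pi+\pi'\le b-1-\pi+\pi'.$$
Finally, $\ell(\lambda)-\ell(\lambda')=m_1$. In case (C) this has parity $\pi$. In case (O), $m'_0\equiv r'$ and $\lfloor r'/2\rfloor-\lfloor(r'-1)/2\rfloor\equiv r'+1$ modulo $2$. So (4) gives $\theta(\lambda)=\theta(\lambda')+\pi$ in both cases.

(c) Case (S) follows from (a) and (b).

In the other cases, let $i$ be the largest row length and $\lambda''$ the state left after all rows of length $i$. By induction, the data on the shorter rows determine $\lambda''$.

- If $\dim M_i$ is odd, there is one single step of length $i$, and it has $\pi=\delta_i+\theta(\lambda'')$.
- If $\dim M_i$ is even, there are none or two. There are two exactly when $\sigma_i\not\cong\sigma_i\otimes\det$ and $\delta_i=\theta(\lambda'')+1$, and then (b) gives their parities.

So $(p(\lambda),\sigma(\lambda))$ determines $\lambda$.

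It remains to treat the twist in case (O). If $m_0=0$, all steps are pair steps, and (3) gives $d>0$ whenever $k$ is odd. Thus $\sigma(\lambda)\cong\sigma(\lambda)\otimes\det_V$.

Suppose $m_0>0$. Pair steps preserve $m_0$, so there is a last single step $\nu\to\nu'$, and $\nu'$ has $m_0=0$. The length $i$ of this step is the smallest with $\sigma_i\not\cong\sigma_i\otimes\det$. By (4) the step has $\pi=1$. Since $\nu'$ has no zero entries, $\delta_i=\theta(\nu')+1$ depends only on $p(\lambda)$ and $i$. Twisting by $\det_V$ changes $\delta_i$, so $\sigma(\lambda)\otimes\det_V$ is not an output of the algorithm. ∎

Given Theorem A, formulas (2) and (4) compute $\Phi(O,\sigma)$, starting from the shortest rows.

## 4. Characters of free resolutions

In §§4–6, $G=G(V)$ denotes $Sp(V)$, $O(V)$ or $Spin(V)$ in cases (C), (O) and (S) respectively. In case (S) we consider only genuine representations, meaning those on which the kernel of $Spin(V)\to SO(V)$ acts nontrivially. Subgroups are then lifted to the spin group.

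In case (O), the restriction of $IC(x)$ to $SO(V)$ is simple or a sum of two conjugate simple objects. We let $\Phi(x)$ be the corresponding weight with $\lambda_n\ge0$. By Clifford theory the fibres of $\Phi$ are the sets $\{x,x\otimes\det\}$, and the fibre over $\lambda$ has two elements exactly when $m_0>0$. The same count holds for irreducible representations of $O(V)$ with highest weight $\lambda$.

Fix a real number $v$ with $0<v<1$. Let $t\in\mathbb C^*$ act on $\mathfrak g$ by $t^{-2}$. A bounded $G\times\mathbb C^*$-equivariant coherent complex $\mathcal F$ on $\mathfrak g$ has a finite resolution with terms $E_i\otimes\mathcal O_{\mathfrak g}$. Define its *character* by
$$f_{\mathcal F}(g)=\sum_i(-1)^i\operatorname{tr}\big((g,v),E_i\big).$$
This is the trace of $(g,v)$ on the derived fibre of $\mathcal F$ at any fixed point. In particular,
$$f_{\mathcal F}(g)=0\quad\text{if }\operatorname{Ad}(g)\xi=v^2\xi\text{ for some }\xi\notin\operatorname{supp}\mathcal F. \tag{5}$$

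Make $IC(x)$ equivariant for $G\times\mathbb C^*$. Normalize it so that its fibre at $e$ is $\sigma$ in degree $0$, with trivial action of the elements $(t^h,t)$. Let $f_x$ be its character. For $s\in Q$ put
$$D_e(s)=\det(1-v^{2}v^hs\mid\mathfrak g^e).$$
This is nonzero on a maximal compact subgroup of $Q$, because $h$ has nonnegative eigenvalues on $\mathfrak g^e$.

**Lemma 2.** *Let $x=(O,\sigma)$ and $\lambda=\Phi(x)$.*

(a) *For $s\in Q$ we have $f_x(v^hs)=\operatorname{tr}\sigma(s)\,D_e(s)$.*

(b) *Every weight of every irreducible character occurring in $f_x$ lies in the convex hull of the signed permutations of $\lambda$.*

(c) *The $f_y$ with $\Phi(y)\le_{\rm lex}\lambda$ form a basis for the span of the irreducible characters with highest weight $\le_{\rm lex}\lambda$.*

*Proof.* (a) The Slodowy slice $e+\mathfrak g^{e^-}$ is transverse to $O$ and meets $\overline O$ only at $e$. So $IC(x)$ restricts to the skyscraper sheaf $\sigma$ at $e$. Now use the Koszul resolution and $(\mathfrak g^{e^-})^*\cong\mathfrak g^e$.

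(b) We may restrict to $G^\circ$. By the Koszul resolution, the derived fibre of $A_\mu$ at $0\in\mathfrak g$ is computed from the cohomology of line bundles on the flag variety with weights $\mu-\beta$, where $\beta$ is a sum of distinct positive roots. Bott's theorem gives highest weights $w(\mu+\rho-\beta)-\rho$. These are $\le\mu$, since $\rho-\beta$ is a weight of the representation with highest weight $\rho$.

By Bezrukavnikov's theorem and induction, $IC(x)$ lies in the triangulated category generated by the $A_\mu$ with $\mu\le\lambda$. So its derived fibre at $0$ has highest weights $\le\lambda$.

(c) The $f_y$ are linearly independent: given a relation, choose a maximal orbit occurring in it and apply (5) and (a). They lie in the stated span by the proof of (b). The two index sets are finite and have the same size, except when $G^\circ$ is a torus, where the claim is immediate. ∎

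The *top weight* of a nonzero combination $f$ of irreducible characters is the lexicographically largest highest weight occurring in it. By Lemma 2(c), the top weight of $\sum c_xf_x$ is the largest $\Phi(x)$ with $c_x\neq0$.

In case (O), suppose the top weight $\lambda$ has $m_0>0$. Write the part of $f$ with this highest weight as $\chi_\lambda\,\tau(f)$. Here $\chi_\lambda$ is the character of $[\lambda]$, and $\tau(f)$ is a linear combination of $1$ and $\det$. The symbol $\propto$ will mean equality up to a nonzero constant.

### Removing rows

Let $V=R\perp V'$, where $R=\mathbb C^j\otimes M$ and $\dim M\in\{1,2\}$. Let $e_R\in\mathfrak g(R)$ have $\dim M$ Jordan blocks of size $j$, and let $h_R$ be the semisimple element of its triple. If $\dim M=2$, let $z\in\mathbb C^*$ act on $M$ with eigenvalues $z^{\pm1}$. If $\dim M=1$, put $z=1$.

**Lemma 3.** *Suppose that $x=(O,\sigma)$ and that all rows of $O$ have length at most $j$. Then*
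$$f_x(v^{h_R}z\oplus g')=\det(1-v^{j+1}z\otimes g'\mid M\otimes V')\ \tilde f(z,g'),\qquad \tilde f=\sum_{x'}c_{x'}(z)f_{x'}(g'),$$
*where the sum is finite and runs over pairs $x'=(G(V')\cdot e',\sigma')$.*

*If $c_{x'}\ne0$, then $e_R+e'\in\overline O$. If $e_R+e'\in O$, then*
$$c_{x'}(z)=D_{e_R}(z)\operatorname{tr}\big(z,\operatorname{Hom}_{Q'}(\sigma',\sigma)\big). \tag{6}$$

*Proof.* We have $\mathfrak g=\mathfrak g(R)\oplus\mathfrak g(V')\oplus(R\otimes V')$. Let $Y\cong M\otimes V'$ be the $(1-j)$-eigenspace of $h_R$ in the last summand. The affine space $e_R+\mathfrak g(V')+Y$ is stable under the elements $(t^{h_R}z\oplus g',t)$ of $G\times\mathbb C^*$.

An element $y\in Y$ maps the highest weight space of $R$ to $V'$, and it is determined by this map. It kills the other weight spaces of $R$. So for $\xi=e_R+\xi'+y$ and $u$ in the lowest weight space of $R$,
$$\xi^ju=y(e_R^{j-1}u).$$
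Thus $\xi\in\overline O$ forces $y=0$.

Restrict $IC(x)$ to this affine space, in the derived sense, and push it forward to $\mathfrak g(V')$. The result is coherent and is supported on the closed set
$$Z'=\{\xi':e_R+\xi'\in\overline O\}.$$
Let $\tilde f$ be its character. Dévissage and the Koszul resolution of $\{y=0\}$ give the factorization.

Take an orbit that is maximal among those with some $c_{x'}\ne0$. By (5) and Lemma 2(a), $\tilde f(z,v^{h'}s')$ is not identically zero, so $e'\in Z'$. Since $Z'$ is closed, this proves the claim about supports.

Suppose $e=e_R+e'\in O$. Then the orbit of $e'$ is maximal in $Z'$, so only its terms contribute to $\tilde f(z,v^{h'}s')$. For $i\le j$, the highest weights of $\mathbb C^j\otimes\mathbb C^i$ are the weights of $\mathbb C^i$ increased by $j-1$. Hence
$$D_e(z,s')=D_{e_R}(z)\,D_{e'}(s')\det(1-v^{j+1}z\otimes v^{h'}s').$$
Applying Lemma 2(a) to both sides of the factorization gives (6). ∎

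When $\dim M=2$ and $j=k$, the Laurent polynomial $D_{e_R}(z)$ has top degree $\kappa$. Indeed, the $z^2$-eigenspace of $\mathfrak g(R)^{e_R}$ is the kernel of $e_R$ on $S^2\mathbb C^k$ if $\varepsilon=0$, and on $\Lambda^2\mathbb C^k$ if $\varepsilon=1$. It has dimension $\kappa/2$.

## 5. The effect of one step on top weights

Let $\Phi(x)=\lambda$ be a state and put $f=f_x$. Let $R$ correspond to the row or rows produced by the first step, of length $j$. Throughout this section, assume that all rows of $O$ have length at most $j$.

For a pair step, let $f'$ be the coefficient of $z^{d+\kappa}$ in $\tilde f$. For a single step, let $f'=\tilde f$.

**Lemma 4.** *The function $f'$ is nonzero and has top weight $\lambda'$. For a pair step in case (O) with $m_0>0$, we have $\tau(f')\propto\det\cdot\,\tau(f)$.*

We use the following standard way to read off top weights. Write $V=U\oplus V_0\oplus U^*$, with $U$ spanned by the first few coordinates, and let $u$ run over the diagonal torus of $GL(U)$. In an irreducible character with highest weight $(\mu_U,\mu_0)$, the lexicographically largest monomial in $u$ is $u^{\mu_U}$. Its coefficient is the irreducible character of $G(V_0)$ with highest weight $\mu_0$, with the same twist by $\det$.

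*Proof for a pair step.* Let $U$ correspond to the entries $\lambda_i>a+1$, let $R$ correspond to the entries $a$ and $a+1$, and let $V_0$ be the remaining summand. Thus $\dim V_0=\sum_{|c|<a}m_c$.

Let $F(g_0)$, for $g_0\in G(V_0)$, be the coefficient in $f$ of the monomial given by all entries $\lambda_i\ge a$. Its top weight consists of the remaining entries, and $\tau(F)=\tau(f)$ when these are defined.

Consider a weight of $f$ that agrees with $\lambda$ on $U$. By Lemma 2(b), its $R$-coordinates have sum at most $am_a+(a+1)m_{a+1}$. Equality holds only if they are a permutation of those of $\lambda$.

Order monomials in $(u,z)$ lexicographically, with $z$ last. The leading term of $f(v^{h_R}z\oplus g')$ is then a positive multiple of
$$u^{\lambda_U}z^{am_a+(a+1)m_{a+1}}F(g_0).$$
The determinant in Lemma 3 has leading term $\propto(\prod u_i^2)\,z^{\dim V_0}\det g_0$. So the leading term of $\tilde f$ is
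$$\propto u^{\lambda_U-(2,\dots,2)}z^{d+\kappa}F(g_0)\det g_0 .$$
Both assertions follow. ∎

*Proof for a single step.* Let $U$ correspond to the entries $\lambda_i>1$, and write $V_0=R\perp V'_0$. Let $F$ be the coefficient of $u^{\lambda_U}$ in $f$. The leading term in $u$ of the determinant in Lemma 3 is $\propto(\prod u_i)\det(1-v^{b+1}g_0')$. So it suffices to show that
$$F'(g'_0)=\frac{F(v^{h_R}\oplus g'_0)}{\det(1-v^{b+1}g'_0)}$$
is nonzero and has top weight zero.

In case (S), $\dim V'_0\le1$ and $F$ is a nonzero multiple of a spin or half-spin character. Such a character is positive at $v^{h_R}$, which proves the claim.

Now consider cases (C) and (O), and put $N_0=\dim V_0=m_0+2m_1$. The top weight of $F$ is $(1^{m_1},0,\dots,0)$. So $F$ is a combination of exterior powers, and we can write
$$F(g)=\phi\big(\det(1-tg)\big)$$
for a nonzero linear functional $\phi$ on polynomials in $t$ of degree at most $N_0$. Put $\phi_i=\phi(t^i)$. In case (C) we choose $\phi$ with $\phi_i=\phi_{N_0-i}$. In both cases $\phi_i=0$ for $m_1<i<N_0-m_1$. In case (O) a single step has $m_0>0$, and
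$$\tau(f)\propto\phi_{m_1}+(-1)^N\phi_{N_0-m_1}\det. \tag{7}$$

The element $-1\in G$ acts on $IC(x)$ by a scalar, so $F(-g)=\pm F(g)$. If $N$ is odd, twist by $\det$ if necessary so that $\phi_{m_1}\ne0$. Then in all cases $\phi_i=0$ for $i$ in
$$Z=\{0\le i\le N_0:\ m_1<i<N_0-m_1\ \text{ or }\ i\not\equiv m_1 \pmod 2\}.$$

Let $w_c(t)=\prod(1-v^it)$, the product over $i=c-1,c-3,\dots,1-c$. We claim that $\phi$ kills every multiple of $w_{b+2}$ of degree at most $N_0$.

No element of $\overline O$ has a Jordan block of size $b+2$. By (5), $\phi$ therefore kills $w_{b+2}(t)\det(1-tg'')$ for every isometry $g''$ of a space of dimension $N_0-b-2$. In case (O) these determinants span all polynomials of degree at most $N_0-b-2$. In case (C) they span the palindromic ones, and the symmetry of $\phi$ handles the antipalindromic ones. This proves the claim.

Thus $\phi$ is a combination of evaluations at the roots of $w_{b+2}$:
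$$\phi_i=\varphi(i),\qquad \varphi(y)=\sum_{c=b+1,\,b-1,\dots,\,-b-1}B_c\,v^{cy}.$$
Put $\alpha=B_{b+1}$ and $\beta=v^{-(b+1)N_0}B_{-b-1}$. In case (C), averaging lets us assume $\varphi(N_0-y)=\varphi(y)$, so that $\alpha=\beta$.

The polynomial $w_b$ vanishes at all the evaluation points except $v^{\pm(b+1)}$. Also $\det(1-t^{-1}g)=t^{-N_0}\det(-g)\det(1-tg)$ for $g\in G(V_0)$. Hence
$$F'=w_b(v^{b+1})\big(\alpha+(-1)^N\beta\det\big). \tag{8}$$

The function $\varphi$ has at least $b$ real zeros, counted with multiplicity:

- If $N$ is odd, then $|Z|=m_0+m_1\ge b$.
- In case (O) with $N$ even, $|Z|=m_0-1+2\lceil m_1/2\rceil=b$.
- In case (C) with $m_0>0$, $|Z|=b-1$, and the zero at $N_0/2$ is at least double by symmetry.
- In case (C) with $m_0=0$, the inequality $b>k$ forces $m_1$ to be odd, and $|Z|=m_1+1=b$.

If $\alpha=\beta=0$, then $v^{(b-1)y}\varphi(y)$ is a polynomial of degree less than $b$ in $v^{2y}$. It would then vanish identically, which is impossible.

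So (8) is nonzero in case (C), and in case (O) when $V'_0\ne0$. In case (O) with $V_0'=0$, we have $m_1=0$ and $F$ is a nonzero constant. ∎

## 6. Proof of Theorem A

We use induction on $N$, the case $N=0$ being trivial. In case (O) we prove that $\Phi(O_{p(\lambda)},\sigma(\lambda))=\lambda$ for the full orthogonal group. When $m_0>0$, we prove at the same time that the character $f$ of this pair satisfies
$$\tau(f)\propto{\det}^{\lfloor (r(\lambda)-1)/2\rfloor}\cdot\begin{cases}1&N\text{ odd},\\ 1-v^{m_0}\det&N\text{ even}.\end{cases} \tag{9}$$

### Step 1: the orbit and the extremal weight

Consider pairs up to twisting by $\det$ in case (O), and up to conjugation by a reflection in case (S). Call these *classes*. Then $\Phi$ is a bijection from classes to states.

In cases (C) and (O), let $\Theta(\lambda)$ be the class of $(O_{p(\lambda)},\sigma(\lambda))$. In case (S), let it be any genuine class with Jordan type $p(\lambda)$ and extremal weight $d(\lambda)$. Such a class exists because every label satisfies $d\equiv k/2\pmod{\mathbb Z}$. By Lemma 1(c), $\Theta$ is injective.

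Define the *size* of a class to be
$$(\text{Jordan type},\ \text{sum of the squares of the coordinates of an extremal weight}).$$
Order partitions lexicographically, and then order sizes lexicographically. The sizes are well ordered, and each is the size of finitely many classes. We claim that
$$\operatorname{size}\Phi^{-1}(\lambda)\ge\operatorname{size}\Theta(\lambda). \tag{10}$$

Let $\Phi(O,\sigma)=\lambda$. If the first row of $O$ is longer than that of $p(\lambda)$, there is nothing to prove. Otherwise Lemma 4 applies, and $f'$ involves some $f_{x'}$ with $\Phi(x')=\lambda'$. By induction, $x'$ has Jordan type $p(\lambda')$ and extremal weight $d(\lambda')$. By Lemma 3, $\overline O$ contains $e_R+e'$, which has Jordan type $p(\lambda)$.

This proves (10) unless $e_R+e'\in O$. In that case we apply (6).

- For a single step, $\sigma$ contains $\sigma'$.
- For a pair step, $c_{x'}$ contains $z^{d+\kappa}$ and $D_{e_R}$ has top degree $\kappa$. So $\sigma$ contains $z^{d^*}\boxtimes\sigma'$ for some $d^*\ge d\ge0$.

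In both cases (10) follows. Moreover, equality forces $d(\lambda)$ to be an extremal weight of $\sigma$.

We now prove by induction on a size $s$ that $\Phi^{-1}$ maps the states with $\operatorname{size}\Theta(\lambda)=s$ bijectively onto the classes of size $s$. By (10) and the induction hypothesis, every class of size $s$ comes from such a state. Since $\Theta$ is injective, there are no more such states than classes of size $s$. The assertion follows.

Hence equality always holds in (10), and $\Theta$ is bijective.

This settles case (S). Indeed, by Lemma 1(c), any genuine pair with the stated Jordan type and extremal weight corresponds to $\lambda$ or to its outer conjugate. When these two weights differ, their central characters differ.

### Step 2: reduction to one sign

In cases (C) and (O), Step 1 gives
$$\sigma=\boxtimes_i\,[d^{(i)}]\otimes{\det}^{\delta_i^*}$$
for some exponents $\delta_i^*$.

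For a pair step, let $\sigma^\flat$ be the $z^d$-weight space of $\sigma$, which is its highest weight space for $z$. For a single step, let $\sigma^\flat=\sigma|_{Q'}$; here the factor of $\sigma$ on the rows of length $b$ is one-dimensional. In both cases $\sigma^\flat$ is an irreducible representation of $Q'$.

By (6), it is the only representation on the orbit $O_{p(\lambda')}$ that occurs in $f'$. By Lemma 4, it therefore corresponds to $\lambda'$. After twisting $\sigma$ by $\det_V$ if necessary, induction gives $\sigma^\flat=\sigma(\lambda')$. It also shows that $\tau(f')$, when defined, is given by (9) for $\lambda'$.

The equality $\sigma^\flat=\sigma(\lambda')$ implies $\sigma=\sigma(\lambda)$, with one possible exception. The exception arises when the first step is the only step of its length, and the corresponding factor of $Q$ is $O_1$, or is $O_2$ with $d=0$. Then one sign remains to be found.

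### Step 3: single steps

We show that $\delta_b^*=\theta(\lambda)$, and we prove (9). Write $|\lambda|=\sum\lambda_i$, so that $|\lambda|-|\lambda'|=\ell(\lambda)$. We have
$$\sigma(-1_V)=(-1)^{\delta_b^*}\,\sigma^\flat(-1_{V'}). \tag{11}$$
In even dimension, $\sigma(-1)=(-1)^{|\lambda|}$. In odd dimension, $\tau(f)\propto\det^\eta$ for some $\eta$, and $\sigma(-1)=(-1)^{|\lambda|+\eta}$.

*Case (C).* Equation (11) gives $\delta_b^*\equiv\ell(\lambda)\equiv\theta(\lambda)$.

*Case (O), $N$ even.* Here $r$ is even, and $\tau(f')\propto\det^\eta$ with $\eta=\lfloor(r'-1)/2\rfloor=\lfloor(r-1)/2\rfloor$. So (11) gives $\delta_b^*\equiv\theta(\lambda)$.

To prove (9), apply §5 to $f\det^\eta$. By (8), $\beta=0$. Since $|Z|=b$, it follows that
$$\varphi(y)\propto v^y\prod_{i\in Z}(v^{y-i}-v^{i-y}).$$
The set $Z$ has odd size and is stable under $i\mapsto N_0-i$. Hence $\varphi(N_0-m_1)=-v^{m_0}\varphi(m_1)$. Now (7) gives (9).

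*Case (O), $N$ odd.* Write $\tau(f)\propto\det^\eta$. By (11), both claims follow from $\eta\equiv r'/2$.

If $m'_0=0$, then $\sigma(\lambda')$ is invariant under twisting, so we may choose the twist of $\sigma$ for which $\eta\equiv r'/2$.

Suppose $m'_0>0$, and apply §5 to $f\det^\eta$. Comparing (8) with (9) for $\lambda'$ gives
$$\alpha-\beta\det\ \propto\ {\det}^{\eta+r'/2-1}(1-v^{m'_0}\det).$$
So $\beta/\alpha=v^{\pm m'_0}$, and we must show that the sign is negative.

The function $v^{(b+1)y}\varphi(y)$ is a polynomial in $v^{2y}$ of even degree $b+1$. Taking the product of its roots gives
$$\beta/\alpha=\prod v^{2y-N_0},$$
where $y$ runs over the $b+1$ corresponding zeros of $\varphi$.

- If $m_1$ is odd, then $|Z|=b+1$ and $\sum_{i\in Z}(2i-N_0)=-(m_1+1)=-m'_0$. So the sign is negative.
- If $m_1$ is even, then $|Z|=b$, $\sum_{i\in Z}(2i-N_0)=m_0+m_1$ and $m_0'=m_1$. A positive sign would make the remaining zero $y=m_1$, contradicting $\phi_{m_1}\ne0$.

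This completes the induction for every state that begins with a single step.

### Step 4: pair steps

Only the factor $O_2$ with $d=0$ is in question. Since $\Theta$ is surjective, the class of $(O,\sigma)$ is $\Theta(\mu)$ for some state $\mu$.

If $\mu$ began with a single step, Step 3 would give $\Phi(O,\sigma)=\mu\ne\lambda$. So $\mu$ begins with a pair step, with the same $k$ and with $d=0$. The shorter rows give $\Theta(\mu')=\Theta(\lambda')$, so Lemma 1 gives $\mu=\lambda$.

Thus $\Phi(\Theta(\lambda))=\lambda$. For every pair step, (9) follows from Lemma 4, because $r=r'+2$ and $m_0=m'_0$.

### Step 5: connected orthogonal groups

In case (O) with $m_0>0$, restriction to $SO(V)$ now gives the theorem.

If there is no single step, we must also distinguish $\lambda$ from its outer conjugate. Lemma 3 and the pair case of Lemma 4 hold verbatim for $SO(V)$, as they do for $Spin(V)$. They use a block $GL_k\subset GL_n$ and leave $V'$ with its standard coordinates.

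By induction, the argument of Step 1 then shows that $O$ contains the regular nilpotent element of $\prod GL_k$, and that $\sigma$ contains the weight $d(\lambda)$ of its centre. These are the choices made in §2. ∎

## 7. Proof of Theorem B

Now $G$ is semisimple and adjoint. Put $\gamma=h^\vee/2$. By $\mathfrak{sl}_2$-theory in the dual group, $2\gamma$ lies in the root lattice $\Lambda$ and $-\gamma\in W\gamma$. Let $J\subset U(\mathfrak g)$ be the maximal ideal with infinitesimal character $\gamma$. Its associated variety is $\overline O$ [BV].

We use three known results.

**(i) Quantization** ([LMM, Chapters 6 and 9], [MM]; see also [MMY]). Let $\Pi=\operatorname{Aut}(\widetilde O/O)$. The irreducible Harish-Chandra bimodules annihilated on both sides by $J$ are indexed by the irreducible representations $E$ of $\Pi$. They satisfy $X_E\cong(\mathbb C[\widetilde O]\otimes E)^\Pi$ as representations of $G$.

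**(ii) The Cohen–Macaulay property** [Br]. The ring $\mathbb C[G/(G^e)^\circ]$ is Cohen–Macaulay.

**(iii) Coherent continuation** ([V1], [V2, Chapter 7]). Every irreducible Harish-Chandra module $X$ belongs to a coherent family whose values involve only irreducible modules of Gelfand–Kirillov dimension at most that of $X$.

**Local systems.** Let $\sigma$ be an irreducible local system on $O$. By (ii), $\operatorname{Ind}_{G^e}^G\sigma$ is a maximal Cohen–Macaulay module on $\overline O$. After a shift it therefore satisfies the strict support and cosupport conditions on the boundary, so it is $IC(O,\sigma)$.

Since $\Phi$ is injective, (1) now gives the following.

(∗) *For any nonzero local system $\mathcal L$ on $O$, the maximal weights in the expansion of $\Gamma(O,\mathcal L)$ in the $I_\mu$ are the maximal elements among the $\Phi(O,\sigma)$ with $\sigma\subset\mathcal L$.*

**Upper bound.** Let $X(\mu,\nu)$ be the principal series with Zhelobenko parameter $(\mu,\nu)$. Its restriction to $G$ is $I_{\mu-\nu}$, which depends only on the $W$-orbit of $\mu-\nu$.

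In the Grothendieck group, each $X_E$ is a combination of the $X(\gamma,w\gamma)$. Since $-\gamma\in W\gamma$, the weight $\gamma-w\gamma$ lies in the convex hull of $Wh^\vee$. So $X_E$ involves only $I_\mu$ with $\mu\le h^\vee$. By (i) and (∗), every local system $\sigma$ occurring in the cover has $\Phi(O,\sigma)\le h^\vee$.

**The bound is attained.** Apply (iii) to the irreducible bimodule $U(\mathfrak g)/J$. The resulting coherent family on $(\gamma+\Lambda)\times(\gamma+\Lambda)$ has the form
$$\Xi(\mu,\nu)=\sum_w a_wX(\mu,w\nu),\qquad \Xi(\gamma,\gamma)=U(\mathfrak g)/J,$$
where $w$ runs over the integral Weyl group of $\gamma$.

The trivial representation of $G$ occurs once in $U(\mathfrak g)/J$. It occurs once in $I_0$ and in no other $I_\mu$. Hence
$$\sum_{w\gamma=\gamma}a_w=1.$$

Because $2\gamma\in\Lambda$, we may evaluate the family at $(\gamma,-\gamma)$:
$$\Xi(\gamma,-\gamma)|_G=\sum_wa_wI_{\gamma+w\gamma}.$$
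Comparing lengths shows that $\gamma+w\gamma$ is conjugate to $2\gamma$ only if $w\gamma=\gamma$. So $I_{h^\vee}$ has coefficient $1$ in this sum.

Every irreducible constituent of $\Xi(\gamma,-\gamma)$ has infinitesimal character $(\gamma,\gamma)$ and Gelfand–Kirillov dimension at most $\dim O$. Its two annihilators are primitive ideals contained in $J$. A proper inclusion of primitive ideals strictly lowers the Gelfand–Kirillov dimension of the quotient, so both annihilators equal $J$.

Thus every constituent is one of the $X_E$, and some $X_E$ involves $I_{h^\vee}$. By (i) and (∗), $h^\vee=\Phi(O,\sigma)$ for a local system $\sigma$ occurring in the cover. Applying (∗) to the permutation local system of the cover gives the stated expansion of $\mathbb C[\widetilde O]$. ∎
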